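\documentclass{amsart}

\usepackage{amsmath, amssymb, amsthm, mathtools}
\usepackage[hidelinks]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}

\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}

\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\norm}[1]{\left\lVert {#1}\right\rVert}

\renewcommand{\theenumi}{\roman{enumi}}

\title{Split extensions of quasidiagonal $C^*$-algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every split extension of quasidiagonal $C^*$-algebras is quasidiagonal, answering a question of N.~Brown. We also characterize quasidiagonality of semisplit extensions in terms of $KK$-theory, and we show that a split extension of MF algebras need not be MF.
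\end{abstract}

\maketitle

\renewcommand{\thethm}{\Alph{thm}}
\section*{Introduction}

Quasidiagonality is a finite dimensional approximation property for $C^*$-algebras which originates in Halmos's work on single operators. By a theorem of Voiculescu in \cite{V91}, a $C^*$-algebra is quasidiagonal precisely when it admits completely positive, contractive maps into matrix algebras which are approximately multiplicative and approximately isometric (see Definition~\ref{defQD}). Dropping complete positivity gives the larger class of MF algebras, introduced by Blackadar and Kirchberg in \cite{BK97}.

For nuclear $C^*$-algebras the two properties coincide, and they are known to hold in great generality. For example, Tikuisis, White, and Winter showed in \cite{TWW17} that a separable, nuclear $C^*$-algebra with a faithful trace is quasidiagonal if it satisfies the universal coefficient theorem (UCT). Outside the nuclear setting, there is much more room for pathology. Wassermann constructed MF algebras which are not quasidiagonal in \cite{W91}. Recently, Ozawa proved in \cite{O26} that the hyperfinite $\mathrm{II}_1$ factor is not quasidiagonal, and Moradi proved in \cite{M26} that quasidiagonality does not pass to maximal tensor products.

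This paper concerns the behavior of quasidiagonality under extensions
\begin{equation}\label{ext}
0 \longrightarrow I \longrightarrow E \overset{q}\longrightarrow B \longrightarrow 0.
\end{equation}
The Toeplitz algebra shows that $E$ may fail to be quasidiagonal when $I$ and $B$ are quasidiagonal, the obstruction being the Fredholm index. Building on work of Spielberg in \cite{S88}, Brown and Dadarlat studied in \cite{BD04} whether all obstructions come from $K$-theory. When $B$ is separable and nuclear and $I$ is $\sigma$-unital, they showed that $E$ is quasidiagonal if the extension has trivial class in $\mathrm{Ext}$, and, assuming the UCT for $B$, if both boundary maps vanish.

The basic case is that of a \emph{split} extension, where $q$ has a right inverse which is a $^*$-homomorphism. In \cite[Section~8]{B04}, Brown asked whether a split extension of quasidiagonal $C^*$-algebras is quasidiagonal. The answer was known to be positive when the ideal or the quotient is nuclear. In that case, Kasparov's absorption theorem from \cite{K80} allows one to replace the splitting by a representation with scalar entries, and this replacement is unavailable in general. To our knowledge, the question has remained open. Our first result answers it with no additional hypotheses.

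\begin{thm}\label{thmA}
If the extension \eqref{ext} splits and $I$ and $B$ are quasidiagonal, then $E$ is quasidiagonal.
\end{thm}

An extension is \emph{semisplit} if $q$ has a completely positive, contractive right inverse. A semisplit extension of separable $C^*$-algebras has a class $[E] \in KK^1(B,I)$. Theorem~\ref{thmA} leads to the following criterion, which removes nuclearity from the results of Brown and Dadarlat stated above.

\begin{thm}\label{thmB}
Suppose \eqref{ext} is a semisplit extension of separable $C^*$-algebras and that $I$ and $B$ are quasidiagonal. The following are equivalent:
\begin{enumerate}
\item\label{B1} $E$ is quasidiagonal;
\item\label{B2} there is an embedding $j$ of $I$ into a separable, quasidiagonal $C^*$-algebra such that $j_*[E] = 0$.
\end{enumerate}
If $B$ satisfies the UCT, these are also equivalent to the following:
\begin{enumerate}
\setcounter{enumi}{2}
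\item\label{B3} there is an embedding $j$ of $I$ into a separable, quasidiagonal $C^*$-algebra such that $j_*$ vanishes on the image of the index map $K_1(B) \to K_0(I)$.
\end{enumerate}
\end{thm}

In particular, when $B$ satisfies the UCT, $E$ is quasidiagonal as soon as the index map takes values in the torsion subgroup of $K_0(I)$. Indeed, one can take $j$ to be the embedding of $I$ into its tensor product with the universal UHF algebra.

It is natural to ask whether Theorem~\ref{thmA} holds for MF algebras. It turns out that the hypothesis on the quotient can be weakened in this way, while the hypothesis on the ideal cannot.

\begin{thm}\label{thmC}
The following hold for split extensions \eqref{ext} of separable $C^*$-algebras.
\begin{enumerate}
\item\label{C1} If $I$ is quasidiagonal and $B$ is MF, then $E$ is MF.
\item\label{C2} There is such an extension in which $I$ is MF and $B$ is residually finite dimensional, but $E$ is not MF.
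\end{enumerate}
\end{thm}

The proof of Theorem~\ref{thmA} avoids absorption theorems with coefficients in $I$. We first compress the ideal to a matrix algebra, and then dilate the resulting completely positive map on $B$ to a representation. This embeds $E$ in an ultraproduct of split extensions of $B$ by the compact operators, which are quasidiagonal by Voiculescu's theorem. A quasicentral approximate unit, used as in Arveson's work \cite{A77}, provides the completely positive lifts.

The example in Theorem~\ref{thmC}\eqref{C2} relies on property~(T). Its ideal is the stabilization of an algebra of the type considered by Wassermann, and its quotient is built from a mapping cone. The idea of obstructing matrix approximations by infinite projections obtained from Kazhdan projections is not ours; it is used in \cite{O26, M26} and in the recent constructions of non-MF groups. The role of the mapping cone is to confine the Kazhdan projection to one fiber, where it can be made properly infinite. As a by-product, we strengthen Moradi's theorem by embedding every separable $C^*$-algebra in a maximal tensor product of two quasidiagonal $C^*$-algebras (Proposition~\ref{maxtensor}).

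Section~\ref{sec:prelim} collects the background we need, and Section~\ref{sec:reduction} contains the dilation argument. Theorems~\ref{thmA}, \ref{thmB}, and~\ref{thmC} are proved in Sections~\ref{sec:A}, \ref{sec:B}, and~\ref{sec:C}.

\setcounter{thm}{0}
\numberwithin{thm}{section}

\section{Preliminaries}\label{sec:prelim}

We write cpc for completely positive, contractive and ucp for unital, completely positive. The symbol $\otimes$ denotes the minimal tensor product, $\cK$ denotes the compact operators on $\ell^2$, and $M(I)$ is the multiplier algebra of $I$. Fix a free ultrafilter $\omega$ on $\mathbb N$. The norm ultraproduct of $C^*$-algebras $D_n$ is denoted $\prod_\omega D_n$, and $[d_n]$ is the class of a bounded sequence $(d_n)$. We refer to \cite{BO08} for the theorems of Arveson and Stinespring, multiplicative domains, and quasicentral approximate units.

\begin{defi}\label{defQD}
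A $C^*$-algebra $A$ is \emph{quasidiagonal} if for every finite set $\cF \subset A$ and $\epsilon > 0$, there is a cpc map $\phi \colon A \to M_k$ such that, for all $a,b \in \cF$,
$$\norm{\phi(ab) - \phi(a)\phi(b)} < \epsilon \quad \text{and} \quad \norm{\phi(a)} > \norm{a} - \epsilon.$$
A separable $C^*$-algebra is \emph{MF} if it embeds in $\prod_n M_{k_n} / \bigoplus_n M_{k_n}$ for some sequence $(k_n)$, or equivalently, in some $\prod_\omega M_{k_n}$.
\end{defi}

Both properties pass to subalgebras, to unitizations, and to tensor products with AF-algebras. The MF property is determined by the norms of finitely many $^*$-polynomials at a time, so a separable subalgebra of an ultraproduct of MF algebras is MF (see \cite{BK97}).

A representation is \emph{essential} if its image contains no non-zero compact operator. We will use the following results of Voiculescu from \cite{V76, V91}; see also \cite[Sections~1.7, 7.2, and~7.3]{BO08}.

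\begin{thm}\label{voic}
Let $A$ be a separable, unital $C^*$-algebra and let $\rho$ be a faithful, essential, unital representation of $A$ on a separable Hilbert space $H$.
\begin{enumerate}
\item\label{V1} Any other such representation is unitarily equivalent to $\rho$ modulo the compact operators. In particular, the isomorphism class of $\rho(A) + \cK(H)$ does not depend on $\rho$.
\item\label{V2} If $A$ is quasidiagonal, there are finite rank projections $P_n$ increasing strongly to $1$ with $\norm{[P_n, \rho(a)]} \to 0$ for all $a \in A$. In particular, $\rho(A) + \cK(H)$ is quasidiagonal.
\end{enumerate}
Furthermore, the cone $C_0((0,1], D)$ is quasidiagonal for every $C^*$-algebra $D$.
\end{thm}

For Theorem~\ref{thmB}, we need three facts about semisplit extensions of separable $C^*$-algebras, for which we refer to \cite[Sections~15, 17.6, and~19.5]{B98}. First, the class $[E] \in KK^1(B,I)$ is natural for morphisms of extensions, and the boundary maps in $K$-theory are given, up to sign, by the Kasparov product with $[E]$. Second, the inclusion $I \to E$ sends $[E]$ to zero. Third, if $I$ is stable and $[E] = 0$, then the extension splits after adding a split extension. Recall also that if $B$ satisfies the UCT of \cite{RS87} and $D$ is separable with divisible $K$-theory, then an element of $KK^1(B,D)$ is determined by the maps it induces on $K$-theory.

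Finally, let $\Gamma = SL_3(\mathbb Z)$, and fix a finite generating set $S = S^{-1}$. The group $\Gamma$ is infinite and residually finite, and it has property~(T). The next theorem lists the consequences of property~(T) we will use. The first is the spectral gap form of the definition (see \cite{BHV08}), the second is \cite[Theorem~17.2.4]{BO08}, and the third is from \cite{BV93}.

\begin{thm}\label{propT}
The following hold for $\Gamma$.
\begin{enumerate}
\item\label{T1} There is $\kappa \in [0,1)$ such that $|S|^{-1}\sum_{g \in S} U_g \leq \kappa$ for every unitary representation $U$ with no non-zero invariant vector.
\item\label{T2} For each finite dimensional irreducible representation $\pi$, there is a central projection $z_\pi \in C^*(\Gamma)$ which acts in every representation as the projection onto the $\pi$-isotypic subspace.
\item\label{T3} If $U$ is a unitary representation on $H$ and $\cB(H)$ has a state invariant under $\operatorname{Ad} U$, then $U$ has a non-zero finite dimensional subrepresentation.
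\end{enumerate}
\end{thm}

\section{A Reduction to Extensions by the Compact Operators}\label{sec:reduction}

In this section, we compare a split extension with quasidiagonal ideal to the split extensions of the same quotient by the compact operators. Throughout, \eqref{ext} is an extension with $E$ separable and unital, $B$ is non-zero, and $s \colon B \to E$ is a unital $^*$-homomorphism with $q \circ s = \mathrm{id}_B$. We assume $I$ is quasidiagonal, but we make no approximation assumption on $B$.

Choose cpc maps $I \to M_{k_n}$ which are asymptotically multiplicative and asymptotically isometric. Since $1_E \notin I$, they extend to ucp maps on $I + \mathbb C 1_E$, and then, by Arveson's theorem, to ucp maps $\psi_n \colon E \to M_{k_n}$. The induced ucp map
$$\psi \colon E \longrightarrow \prod\nolimits_\omega M_{k_n}$$
restricts to an isometric $^*$-homomorphism on $I$. Hence $I$ lies in the multiplicative domain of $\psi$; that is,
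\begin{equation}\label{multdom}
\psi(ax) = \psi(a)\psi(x) \quad \text{and} \quad \psi(xa) = \psi(x)\psi(a) \qquad (a \in E,\ x \in I).
\end{equation}

By Stinespring's theorem, there are unital representations $\rho_n$ of $B$ on separable Hilbert spaces $H_n$ and isometries $V_n \colon \mathbb C^{k_n} \to H_n$ such that
$$V_n^* \rho_n(b) V_n = \psi_n(s(b)) \qquad (b \in B).$$
After adding a direct summand, we may assume each $\rho_n$ is faithful and essential. Set
$$D_n \coloneqq \rho_n(B) + \cK(H_n).$$
Every element of $E$ can be written uniquely as $x + s(b)$ with $x \in I$ and $b \in B$, so we may define a unital linear map $\Theta \colon E \to \prod_\omega D_n$ by
$$\Theta(x + s(b)) \coloneqq [V_n \psi_n(x) V_n^* + \rho_n(b)].$$

The range of $V_n$ need not be close to invariant under $\rho_n(B)$. The point of the following lemma is that this is harmless on the part of the range which is seen by the ideal.

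\begin{lem}\label{embedding}
The map $\Theta$ is an injective $^*$-homomorphism.
\end{lem}

\begin{proof}
The restrictions of $\Theta$ to $I$ and to $s(B)$ are $^*$-homomorphisms. To prove $\Theta$ is a $^*$-homomorphism, it therefore suffices to show $\Theta(y)\Theta(x) = \Theta(yx)$ for $x \in I$ and $y = s(b) \in s(B)$; products in the other order are obtained by taking adjoints. The difference $\Theta(y)\Theta(x) - \Theta(yx)$ equals $[X_n V_n^*]$, where
$$X_n \coloneqq \rho_n(b) V_n \psi_n(x) - V_n \psi_n(yx).$$
Since $s$ is multiplicative, $V_n^*\rho_n(b^*b)V_n = \psi_n(y^*y)$. Hence
\begin{align*}
[X_n^* X_n] &= \psi(x)^*\psi(y^*y)\psi(x) - \psi(x)^*\psi(y)^*\psi(yx) \\
&\qquad - \psi(yx)^*\psi(y)\psi(x) + \psi(yx)^*\psi(yx).
\end{align*}
By \eqref{multdom}, each of the four products on the right equals $\psi(x^*y^*yx)$. Thus $\lim_\omega \norm{X_n} = 0$, as required.

As $\rho_n$ is faithful and essential, $\norm{k + \rho_n(b)} \geq \norm{b}$ for every compact operator $k$. So the kernel of $\Theta$ is contained in $I$. On $I$, we have $\norm{\Theta(x)} = \norm{\psi(x)} = \norm{x}$.
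\end{proof}

The sequence of maps defining $\Theta$ need not consist of positive maps. The next lemma provides completely positive lifts up to a small error.

\begin{lem}\label{lifts}
For every finite set $\cF \subset E$ and $\epsilon > 0$, there are ucp maps $\Lambda_n \colon E \to D_n$ such that $\norm{[\Lambda_n(a)] - \Theta(a)} < \epsilon$ for all $a \in \cF$.
\end{lem}

\begin{proof}
For a positive contraction $e \in I$, define $T_e \colon E \to E$ by
$$T_e(a) \coloneqq e^{1/2} a e^{1/2} + (1-e)^{1/2} s(q(a)) (1-e)^{1/2}.$$
Let $e$ run through an approximate unit of $I$ which is quasicentral in $E$. Then $T_e(x) \to x$ for $x \in I$, because $q(x) = 0$. Also $T_e(y) \to y$ for $y \in s(B)$, because $s(q(y)) = y$ and $e$ asymptotically commutes with $y$. So we may fix $e$ with $\norm{T_e(a) - a} < \epsilon$ for all $a \in \cF$.

Set $h_n \coloneqq V_n \psi_n(e) V_n^*$, which is a positive contraction in $\cK(H_n)$, and define
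$$\Lambda_n(a) \coloneqq V_n \psi_n(e^{1/2} a e^{1/2}) V_n^* + (1 - h_n)^{1/2} \rho_n(q(a)) (1 - h_n)^{1/2}.$$
Each $\Lambda_n$ is a ucp map into $D_n$. We have $[h_n] = \Theta(e)$ and $[\rho_n(q(a))] = \Theta(s(q(a)))$. Since $\Theta$ is a unital $^*$-homomorphism, it follows that $[\Lambda_n(a)] = \Theta(T_e(a))$ for all $a \in E$, and the result follows from the choice of $e$.
\end{proof}

\section{Proof of Theorem \ref{thmA}}\label{sec:A}

When $B$ is quasidiagonal, so are the algebras $D_n$ of Section~\ref{sec:reduction}. It remains to reduce to the setting of that section and to compose the two approximations.

\begin{proof}[Proof of Theorem~\ref{thmA}]
Let $s \colon B \to E$ be a splitting. Fix a finite set $\cF$ of contractions in $E$ and $\epsilon > 0$. The $C^*$-algebra $E_0$ generated by $\cF$ and $s(q(\cF))$ is separable and invariant under $s \circ q$. So it is a split extension of $q(E_0) \subset B$ by $I \cap E_0 \subset I$. By Arveson's theorem, cpc maps from $E_0$ to a matrix algebra extend to cpc maps on $E$. We may therefore assume $E$ is separable. After adjoining a unit to $E$ and to $B$, we are in the setting of Section~\ref{sec:reduction}.

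Apply Lemma~\ref{lifts} to the set $\cF \cup \{ab : a,b \in \cF\}$ with tolerance $\epsilon/3$. Since $\Theta$ is an isometric $^*$-homomorphism by Lemma~\ref{embedding}, for all $a,b \in \cF$ we have
$$\lim_\omega \norm{\Lambda_n(ab) - \Lambda_n(a)\Lambda_n(b)} < \epsilon \quad \text{and} \quad \lim_\omega \norm{\Lambda_n(a)} > \norm{a} - \epsilon.$$
Fix $n$ for which these finitely many strict inequalities hold. By Theorem~\ref{voic}\eqref{V2}, $D_n$ is quasidiagonal. If $\phi \colon D_n \to M_k$ is a cpc map which is sufficiently multiplicative and isometric on $\Lambda_n(\cF)$, then $\phi \circ \Lambda_n$ satisfies the conditions of Definition~\ref{defQD}.
\end{proof}

\section{Proof of Theorem \ref{thmB}}\label{sec:B}

We will deduce Theorem~\ref{thmB} by embedding $E$ in a split extension. The construction follows the strategy of \cite{BD04}, with Theorem~\ref{thmA} taking the place of absorption.

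\begin{lem}\label{pushforward}
Suppose \eqref{ext} is a semisplit extension of separable $C^*$-algebras, $D$ is separable, and $j \colon I \to D$ is an embedding with $j_*[E] = 0$. Then $E$ embeds in a split extension of $B$ by $M_2(D \otimes \cK)$.
\end{lem}

\begin{proof}
The closed right ideal $\cE \coloneqq \overline{j(I)D}$ is a countably generated Hilbert $D$-module on which $I$ acts faithfully and non-degenerately by compact operators. This action extends to $M(I)$, and hence to $E$. By the stabilization theorem of \cite{K80}, $\cE \oplus \ell^2(D) \cong \ell^2(D)$. Letting $E$ act by zero on the second summand, we obtain a $^*$-homomorphism
$$\lambda \colon E \longrightarrow M(D \otimes \cK)$$
which restricts to an embedding of $I$ in $D \otimes \cK$. This embedding has the same class as $j$ in $KK(I,D)$, since the module $\{f \in C([0,1],D) : f(0) \in \cE\}$ gives a homotopy between the cycles $(\cE, j, 0)$ and $(D, j, 0)$.

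The map $\lambda$ induces a Busby map $\tau \colon B \to M(D \otimes \cK)/(D \otimes \cK)$. The corresponding extension is semisplit, and $(\lambda, q)$ is a morphism from \eqref{ext} into it which is the identity on $B$. By naturality, its class is $j_*[E] = 0$. Hence there are $^*$-homomorphisms $\sigma_0 \colon B \to M(D \otimes \cK)$ and $\sigma \colon B \to M_2(M(D \otimes \cK))$ such that
$$\big(\lambda(a) \oplus \sigma_0(q(a))\big) - \sigma(q(a)) \in M_2(D \otimes \cK) \qquad (a \in E).$$
Then $a \mapsto \big(\lambda(a) \oplus \sigma_0(q(a)),\, q(a)\big)$ embeds $E$ in
$$\{(m,b) \in M_2(M(D \otimes \cK)) \oplus B : m - \sigma(b) \in M_2(D \otimes \cK)\},$$
and this extension is split by $b \mapsto (\sigma(b), b)$.
\end{proof}

The following lemma explains why the exponential map does not appear in Theorem~\ref{thmB}\eqref{B3}.

\begin{lem}\label{killK1}
Every separable, quasidiagonal $C^*$-algebra $D$ embeds in a separable, quasidiagonal $C^*$-algebra $D'$ with divisible $K$-theory in such a way that the induced map $K_1(D) \to K_1(D')$ is zero.
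\end{lem}

\begin{proof}
We may assume $D$ is unital. Represent $D$ on $H$ and choose projections $P_n$ as in Theorem~\ref{voic}\eqref{V2}. After passing to a subsequence, $\sum_n \norm{[P_n, d]} < \infty$ for all $d$ in a countable dense subset of $D$. Set $P_0 \coloneqq 0$ and $Q_n \coloneqq P_n - P_{n-1}$. For such $d$, the operator
$$d - \sum_n Q_n d Q_n = \sum_n Q_n d (1 - Q_n)$$
is compact, as the series on the right converges in norm. Therefore
$$D \subset R \coloneqq \prod_n \cB(Q_n H) + \cK(H).$$
The projections $P_n$ asymptotically commute with $R$, so $R$ is quasidiagonal.

Every unitary in a matrix algebra over $R/\cK(H) \cong \prod_n \cB(Q_nH) / \bigoplus_n \cB(Q_nH)$ lifts to a sequence of unitary matrices and hence is an exponential. Thus $K_1(R/\cK(H)) = 0$, and so $K_1(R) = 0$. Since $K_1(D)$ is countable and $K_1$ is continuous, there is a separable $C^*$-algebra $R_0$ with $D \subset R_0 \subset R$ such that $K_1(D) \to K_1(R_0)$ is zero. Let $D'$ be the tensor product of $R_0$ with the universal UHF algebra.
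\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmB}]
If \eqref{B1} holds, the inclusion $I \to E$ satisfies \eqref{B2}. If \eqref{B2} holds, Lemma~\ref{pushforward} embeds $E$ in a split extension of quasidiagonal $C^*$-algebras, so \eqref{B1} follows from Theorem~\ref{thmA}. Since the index map is given by the product with $[E]$, condition \eqref{B2} implies \eqref{B3}.

Now suppose $B$ satisfies the UCT and $j \colon I \to D$ is as in \eqref{B3}. Let $j'$ be the composition of $j$ with the embedding $D \to D'$ of Lemma~\ref{killK1}. The class $j'_*[E] \in KK^1(B,D')$ induces the zero map $K_1(B) \to K_0(D')$ by the choice of $j$, and it induces the zero map $K_0(B) \to K_1(D')$ by the choice of $D'$. As $K_*(D')$ is divisible, the UCT gives $j'_*[E] = 0$. This proves \eqref{B2}.
\end{proof}

\section{Proof of Theorem \ref{thmC}}\label{sec:C}

The first part of Theorem~\ref{thmC} will follow from Lemma~\ref{embedding} once we have an MF version of Theorem~\ref{voic}\eqref{V2}.

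\begin{lem}\label{MFcompacts}
Let $B$ be a separable, unital MF algebra and let $\rho$ be a faithful, essential, unital representation of $B$ on a separable Hilbert space $H$. Then $\rho(B) + \cK(H)$ is MF.
\end{lem}

\begin{proof}
Embed $B$ unitally in $\prod_\omega M_{l_n}$. This algebra acts faithfully on the Hilbert space ultraproduct of the spaces $\mathbb C^{l_n}$. Choose a separable reducing subspace $H_1$ on which $B$ acts faithfully.

Now embed $B$ in $\cQ \coloneqq \prod_\omega (M_{l_n} \otimes M_n)$ through the first tensor factor. The algebra $\cQ$ acts faithfully on the ultraproduct $\mathcal H$ of the spaces $\mathbb C^{l_n} \otimes \mathbb C^n$. It contains every rank one operator on $\mathcal H$, and hence every compact operator. Furthermore, $\mathcal H$ contains a copy $H_0$ of $H_1 \otimes \ell^2$ which reduces $B$, and the representation $\rho_0$ of $B$ on $H_0$ is faithful and essential. Restriction to $H_0$ is therefore an isomorphism from $B + \cK(H_0) \subset \cQ$ onto $\rho_0(B) + \cK(H_0)$. The latter algebra is isomorphic to $\rho(B) + \cK(H)$ by Theorem~\ref{voic}\eqref{V1}.
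\end{proof}

We turn to the counterexample. Suppose $N \subset F$ is a unital inclusion of $C^*$-algebras and $g \mapsto u_g$ is a unitary representation of $\Gamma$ in $N$. Call the inclusion \emph{paradoxical} if $F$ has no state which is invariant under $\operatorname{Ad} u$.

If $N$ is separable, a paradoxical inclusion can be replaced by one in which $F$ is separable. Indeed, for each $x \in F$, the states $\phi$ with $\phi(u_g x u_g^*) = \phi(x)$ for all $g$ form a weak$^*$-compact set. These sets have empty intersection, so finitely many of them do. As states on a subalgebra extend to $F$, we may replace $F$ by the $C^*$-algebra generated by $N$ and the corresponding elements $x$.

Given a paradoxical inclusion $N \subset F$ and a unital $C^*$-algebra $D$, consider the mapping cone
$$C = C(N,F,D) \coloneqq \{f \in C_0((0,1], F \otimes D) : f(1) \in N \otimes D\}.$$
It is a subalgebra of a cone and hence is quasidiagonal by Theorem~\ref{voic}. For $g \in \Gamma$ and $d \in D$, define $v_g, w_d \in C$ by
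$$v_g(r) \coloneqq r\,(u_g \otimes 1) \quad \text{and} \quad w_d(r) \coloneqq r\,(1 \otimes d).$$
Write $t \coloneqq w_1$, which is central and strictly positive in $C$. Since $v_g^* = v_{g^{-1}}$ and $S$ is symmetric, the element
$$z \coloneqq \frac{1}{|S|} \sum_{g \in S} v_g \otimes (v_g^*)^{\op} \in C \otimes_{\max} C^{\op}$$
is a self-adjoint contraction. The next lemma shows that $z$ has a spectral gap, and that the resulting spectral projection lives over the endpoint of the cone.

\begin{lem}\label{gap}
The spectrum of $z$ is contained in $[-1,\kappa] \cup \{1\}$. If $p \in C \otimes_{\max} C^{\op}$ is the spectral projection of $z$ corresponding to $\{1\}$, then
$$\theta(d) \coloneqq (w_d \otimes 1)p$$
defines a $^*$-homomorphism $\theta \colon D \to C \otimes_{\max} C^{\op}$ with $\theta(1) = p$.
\end{lem}

\begin{proof}
Let $\pi$ be an irreducible representation of $C \otimes_{\max} C^{\op}$. It is the product of commuting non-degenerate representations $\pi_1$ of $C$ and $\pi_2$ of $C^{\op}$. By irreducibility, $\pi_1(t)$ and $\pi_2(t^{\op})$ are scalars $r_1, r_2 \in (0,1]$. So $\pi_1$ factors through evaluation at $r_1$. It thus comes from a unital representation of $F \otimes D$ if $r_1 < 1$, and of $N \otimes D$ if $r_1 = 1$. The analogous statement holds for $\pi_2$. In all cases,
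$$\pi_1(v_g) = r_1 U_g \quad \text{and} \quad \pi_2((v_g^*)^{\op}) = r_2 W_g$$
for commuting unitary representations $U$ and $W$ of $\Gamma$. Hence
$$\pi(z) = \frac{r_1 r_2}{|S|} \sum_{g \in S} U_g W_g.$$

If the representation $g \mapsto U_g W_g$ has no non-zero invariant vector, then $\pi(z) \leq \kappa$ by Theorem~\ref{propT}\eqref{T1}. Suppose instead that it has an invariant unit vector $\xi$, so that $U_g^*\xi = W_g\xi$. For $x$ in the image of $\pi_1$, which commutes with $W$, we get
$$\langle U_g x U_g^* \xi, \xi \rangle = \langle x W_g \xi, W_g \xi \rangle = \langle x \xi, \xi \rangle.$$
If $r_1 < 1$, this gives an invariant state on $F$, which is impossible. So $r_1 = 1$, and by symmetry, $r_2 = 1$. Then $\pi(z)$ is the identity on the invariant vectors and is at most $\kappa$ on their orthogonal complement. This proves the claim about the spectrum.

We have also shown that $\pi(p) \neq 0$ forces $r_1 = 1$. As $\pi$ was arbitrary, $(t \otimes 1)p = p$. Each $w_d$ commutes with each $v_g$, so the multiplier $w_d \otimes 1$ commutes with $p$. Finally, $w_d^* = w_{d^*}$ and $w_d w_{d'} = t\,w_{dd'}$, so $\theta$ is a $^*$-homomorphism with $\theta(1) = p$.
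\end{proof}

We now specify the data. Since $\Gamma$ is infinite and residually finite, it has a sequence of pairwise inequivalent irreducible representations $\pi_n \colon \Gamma \to M_{d_n}$. Let $u_g$ be the class of $(\pi_n(g))_n$ in $\prod_n M_{d_n} / \bigoplus_n M_{d_n}$, and let $N$ be the $C^*$-algebra generated by these unitaries. Then $N$ is separable, unital, and MF.

Each projection $z_\pi$ of Theorem~\ref{propT}\eqref{T2} is killed by all but at most one $\pi_n$, so it maps to zero in $N$. Therefore, in a faithful unital representation $N \subset \cB(H)$, the representation $u$ has no non-zero finite dimensional subrepresentation. By Theorem~\ref{propT}\eqref{T3}, the inclusion $N \subset \cB(H)$ is paradoxical. Fix a separable paradoxical inclusion $N \subset F$, and set
$$B_0 \coloneqq C(N, F, \cO_2) \quad \text{and} \quad I \coloneqq N \otimes \cK.$$
A unital representation of the Cuntz algebra $\cO_2$ on $\ell^2$ gives a unital embedding $N \otimes \cO_2 \subset M(I)$. Let $\sigma \colon B_0 \to M(I)$ be evaluation at $1$ followed by this embedding, and define
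$$E_0 \coloneqq \{(m,b) \in M(I) \oplus B_0 : m - \sigma(b) \in I\}.$$
This is an extension of $B_0$ by $I$, split by $s(b) \coloneqq (\sigma(b), b)$.

\begin{prop}\label{notMF}
The $C^*$-algebra $E_0$ is not MF.
\end{prop}

\begin{proof}
Suppose $\Phi \colon E_0 \to \prod_\omega M_{k_n}$ is an embedding. Let $L^2_n$ be $M_{k_n}$ with the Hilbert--Schmidt norm $\norm{\,\cdot\,}_2$, and set $\cQ \coloneqq \prod_\omega \cB(L^2_n)$. Left and right multiplication give commuting $^*$-homomorphisms from $\prod_\omega M_{k_n}$ and its opposite algebra into $\cQ$. Composing with $\Phi \circ s$, we obtain a $^*$-homomorphism
$$\Psi \colon B_0 \otimes_{\max} B_0^{\op} \longrightarrow \cQ.$$
Let $z$, $p$, and $\theta$ be as in Lemma~\ref{gap}, with $D = \cO_2$. Then $\Psi \circ \theta$ is a unital $^*$-homomorphism from $\cO_2$ to $\Psi(p)\cQ\Psi(p)$. An ultraproduct of matrix algebras contains no infinite projection, so $\Psi(p) = 0$.

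On the other hand, let $e \coloneqq 1_N \otimes e_{11} \in I$, where $e_{11}$ is a rank one projection. As $\sigma(v_g) = u_g \otimes 1$, we have $s(v_g)\, e\, s(v_g)^* = e$ for all $g \in \Gamma$. Write $\Phi(e) = [e_n]$ with each $e_n$ a non-zero projection, which is possible since $\Phi(e) \neq 0$, and write $\Phi(s(v_g)) = [v_{g,n}]$. The matrices
$$y_{g,n} \coloneqq v_{g,n} e_n v_{g,n}^* - e_n$$
tend to zero in operator norm along $\omega$, and $y_{g,n}$ has rank at most twice that of $e_n$. Hence
$$\norm{y_{g,n}}_2 \leq \sqrt 2\, \norm{y_{g,n}} \norm{e_n}_2.$$
The algebra $\cQ$ acts on the Hilbert space ultraproduct of the spaces $L^2_n$, and the estimate above shows that the unit vector $[e_n / \norm{e_n}_2]$ is fixed by $\Psi(z)$. It is therefore fixed by $\Psi(p)$, which contradicts $\Psi(p) = 0$.
\end{proof}

The quotient $B_0$ is quasidiagonal. To finish the proof of Theorem~\ref{thmC}, we replace it by a residually finite dimensional algebra.

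\begin{proof}[Proof of Theorem~\ref{thmC}]
For \eqref{C1}, adjoin units to $E$ and $B$. By Lemma~\ref{embedding}, $E$ embeds in $\prod_\omega D_n$, and each $D_n$ is MF by Lemma~\ref{MFcompacts}. Thus $E$ is MF.

For \eqref{C2}, keep the notation above, and note that $I$ is MF. Embed $B_0$ in $\prod_n M_{l_n} / \bigoplus_n M_{l_n}$, and let $B \subset \prod_n M_{l_n}$ be its preimage. Then $B$ is separable and residually finite dimensional. Write $\gamma \colon B \to B_0$ for the quotient map, and consider the split extension of $B$ by $I$ given by
$$E \coloneqq \{(m,b) \in M(I) \oplus B : m - \sigma(\gamma(b)) \in I\}.$$
The map $(m,b) \mapsto (m, \gamma(b))$ is a surjection $E \to E_0$ with kernel $J = 0 \oplus \bigoplus_n M_{l_n}$. Let $c_n \in J$ be the unit of the first $n$ summands. The $c_n$ are central projections in $E$ which form an approximate unit for $J$. So $a \mapsto [(1 - c_n)a]$ is a $^*$-homomorphism $E \to \prod_\omega E$ with kernel $J$. If $E$ were MF, then $E_0 \cong E/J$ would be MF, contradicting Proposition~\ref{notMF}.
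\end{proof}

We end with the application to tensor products mentioned in the introduction. Moradi's example in \cite{M26} is a residually finite dimensional algebra whose maximal tensor square contains a proper isometry. Lemma~\ref{gap} shows that maximal tensor products of quasidiagonal $C^*$-algebras can contain any separable $C^*$-algebra, and that quasidiagonality can be lost even when both factors are exact.

\begin{prop}\label{maxtensor}
For every separable $C^*$-algebra $D$, there is a separable, quasidiagonal $C^*$-algebra $C$ such that $D$ embeds in $C \otimes_{\max} C^{\op}$. If $D$ is exact, then $C$ can be chosen to be exact.
\end{prop}

\begin{proof}
We may assume $D$ is unital. This time, take $N \coloneqq C^*_r(\Gamma)$. Since $\Gamma$ is not amenable, the inclusion $N \subset \ell^\infty(\Gamma) \rtimes_r \Gamma$ is paradoxical. Linear groups are exact by \cite{GHW05}, so this crossed product is nuclear (see \cite[Theorem~5.1.6]{BO08}). Hence there is a paradoxical inclusion $N \subset F$ with $F$ separable and exact. The algebra $C \coloneqq C(N,F,D)$ is separable and quasidiagonal, and it is exact if $D$ is.

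It suffices to show that the map $\theta$ of Lemma~\ref{gap} is injective. Represent $D$ and $D^{\op}$ faithfully and unitally on Hilbert spaces $H$ and $H'$. Evaluation at $1$, together with the left and right regular representations, gives a representation of $C \otimes_{\max} C^{\op}$ on $\ell^2(\Gamma) \otimes H \otimes H'$. Let $\delta \in \ell^2(\Gamma)$ be the point mass at the identity. The subspace $\delta \otimes H \otimes H'$ is fixed pointwise by $z$, and hence by $p$. On this subspace, $\theta(d)$ acts as $1 \otimes d \otimes 1$.
\end{proof}

\end{document}
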